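\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

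\begin{document}
\title[Every Euler flow is an inviscid limit]{The planar Navier--Stokes equations with no-slip boundary: every Euler flow is an inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zero-viscosity limit of the two-dimensional Navier--Stokes equations with the no-slip condition, inside or outside an analytic curve. For flows without symmetry this limit has so far been justified only for a short time. We prove that for any Euler flow whose vorticity is smooth and supported away from the wall, and for any $T>0$, the initial boundary layer can be chosen so that the Prandtl expansion holds in $L^\infty$ on the whole interval $[0,T]$. No force is applied and the wall is at rest. In a bounded domain it follows that every Euler flow with bounded vorticity, and every collision-free motion of point vortices, is a limit of no-slip Navier--Stokes flows. It also follows that for a residual set of fixed finite-energy data the inviscid limit holds globally in time along a sequence of viscosities.
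\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the problem and main results}

Let $\cO\subset\R^2\simeq\mathbb C$ be the interior or the exterior of a regular real-analytic Jordan curve. We compare the Navier--Stokes equations
\begin{equation}\label{NS}
\pa_tu+u\cdot\nabla u+\nabla P=\nu\Delta u,\qquad \operatorname{div}u=0,\qquad u|_{\pa\cO}=0,
\end{equation}
with the Euler equations
\begin{equation}\label{Euler}
\pa_tu^E+u^E\cdot\nabla u^E+\nabla P^E=0,\qquad \operatorname{div}u^E=0,\qquad u^E\cdot n|_{\pa\cO}=0 .
\end{equation}
In the exterior case all velocities belong to $u_\infty+L^2(\cO)$ for a fixed vector $u_\infty$. Both systems are globally well posed; see \cite{Yud,Kik} for \eqref{Euler}.

Kato \cite{Kato} considered solutions of \eqref{NS} whose data converge in $L^2$ to those of a smooth Euler flow. He proved that they converge to this flow if and only if their dissipation vanishes. Unconditional convergence is known for analytic data \cite{SC,NN}, for vorticity supported away from the wall \cite{Mae,HWYZ}, for data analytic near the wall \cite{KVW,BNNT}, and for Gevrey perturbations of concave layers \cite{GMM}. For a point vortex in the half-plane, the viscous solution was constructed by Wang, Yue and Zhang \cite{WYZ1} and by Dalibard and Gallay \cite{DG}, and its inviscid limit was established in \cite{WYZ2}. All these convergence theorems hold on a short time interval. On long intervals one has results for symmetric flows, such as \cite{LMLT}, and bounds on the possible discrepancy \cite{VY}.

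There are two obstacles to going further. Under an adverse pressure gradient the Prandtl layer can become singular. This is proved for certain data in \cite{KVW2}, and it is observed numerically beneath a point vortex \cite{PSW}. Moreover, a smooth layer can be destroyed by shear instability \cite{Gre,GN}. To our knowledge it was therefore open whether a given Euler flow is approached, on a prescribed time interval, by \emph{any} family of solutions of \eqref{NS}. We show that it always is.

After a rescaling, $\pa\cO$ has length $2\pi$. Let $\Gamma:\T\to\pa\cO$ be its arclength parametrization, with the fluid on the left. Let $U(t,x)=u^E(t,\Gamma(x))\cdot\Gamma'(x)$ be the slip velocity. Let $p(t,x)$ be the wall pressure, normalized to have zero mean, so that $\pa_tU+U\pa_xU+\pa_xp=0$. The Prandtl system is
\begin{equation}\label{Prandtl}
\pa_tu+u\pa_xu-\Big(\int_0^Y\pa_xu\Big)\pa_Yu+\pa_xp=\pa_Y^2u,\qquad u|_{Y=0}=0,\qquad \lim_{Y\to\infty}u=U .
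\end{equation}

\begin{theorem}\label{main}
Let $u^E$ be a solution of \eqref{Euler} with initial vorticity in $C_c^\infty(\cO)$, and let $T>0$. There exist a smooth solution $u^P$ of \eqref{Prandtl} on $[0,T]$, with Gaussian decay of $u^P-U$, and constants $C,\nu_0>0$ with the following property. For every $\nu\in(0,\nu_0)$ there is a smooth global solution $u^\nu$ of \eqref{NS} such that
\begin{equation}\label{expansion}
\sup_{0\le t\le T}\Big\|u^\nu-u^E-(u^P-U)\Big(t,x,\frac{d}{\sqrt\nu}\Big)\Gamma'(x)\Big\|_{L^2\cap L^\infty(\cO)}\le C\sqrt\nu .
\end{equation}
Here $d$ is the distance to the wall, $\Gamma(x)$ is the nearest point of the wall, and the last term is set to zero outside a fixed tubular neighborhood. In particular,
\[
\sup_{0\le t\le T}\|u^\nu(t)-u^E(t)\|_{L^2}\le C\nu^{1/4}.
\]
\end{theorem}

Since $T$ is unrelated to the size of the data and to the distance between the vorticity and the wall, we can argue by density. In the next three statements $\cO$ is bounded, and $L^2_\sigma$ is the space of divergence-free $L^2$ fields tangent to the wall.

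\begin{theorem}\label{thm:all}
Let $u^E$ be any solution of \eqref{Euler} with bounded vorticity. There are smooth solutions $u^\nu$ of \eqref{NS} such that, for every $T>0$,
\[
\lim_{\nu\to0}\Big(\sup_{0\le t\le T}\|u^\nu(t)-u^E(t)\|_{L^2}+\nu\int_0^T\|\nabla u^\nu\|_{L^2}^2\,dt\Big)=0 .
\]
\end{theorem}

\begin{corollary}\label{cor:pv}
Let $z_1(t),\dots,z_N(t)$, $0\le t\le T$, be a collision-free solution of the Kirchhoff--Routh point vortex system in $\cO$, with circulations $\gamma_i\ne0$. There are smooth solutions $u^\nu$ of \eqref{NS} such that $\operatorname{curl}u^\nu(t)\to\sum_i\gamma_i\delta_{z_i(t)}$ as $\nu\to0$, in the sense of distributions in $\cO$, for all $t\in[0,T]$.
\end{corollary}

In the last result the initial datum does not depend on the viscosity.

\begin{theorem}\label{thm:generic}
Let $\nu_j\to0$. There is a dense $G_\delta$ subset of $L^2_\sigma$ such that for each $u_0$ in it the following holds. The solutions of \eqref{NS} with viscosity $\nu_j$ and datum $u_0$ have a subsequence which converges in $C([0,T];L^2)$, for every $T$, to an energy-conserving weak solution of \eqref{Euler}.
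\end{theorem}

\begin{remark}
Theorem \ref{main} applies to d'Alembert's steady potential flow past a cylinder, on arbitrarily long time intervals. The time integral of the force on the cylinder can be computed from the momentum balance with a test field that is constant near the cylinder. It therefore tends to zero for our solutions.
\end{remark}

\begin{remark}
The data in Theorem \ref{main} are prepared: the initial boundary layer is chosen in terms of $u^E$ and $T$. We do not prove convergence for every family of data converging to $u^E(0)$, and that part of Kato's problem remains open. We also use that the wall is a closed analytic curve. Finally, it matters that \eqref{NS} has no force. If forces tending to zero in $L^1_tL^2_x$ are allowed, it suffices to cut off $u^E$ in a layer of width $\sqrt\nu$.
\end{remark}

\subsection{Main strategies}

We place a fast thin stream along the wall at the initial time. The idea is suggested by tangential blowing in aerodynamics \cite{Sch}, and by the fast auxiliary flows of Coron's return method \cite{Cor}. That method is combined with analytic estimates in \cite{CMSZ}, where a boundary control and a small force are available.

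\smallskip
\noindent\textbf{The boundary layer.} For large $A$, the equation $\pa_tW+W\pa_xW+\pa_xp=0$ satisfied by $U$ has a second solution $W=A+O(1/A)$. With $E(\xi)=\operatorname{erf}(\xi/2)$ and $\kappa$ very small, we construct a Prandtl solution
\begin{equation}\label{shape}
u^P\approx W\,E\big(Y/\sqrt{t+4}\big)-\min\{\kappa Y,\,W-U\}.
\end{equation}
The first term is a wall layer. Its particles go round the wall so quickly that the pressure gradient averages out, so it does not separate. The second term brings the velocity back from $W$ to $U$. It has constant vorticity, and remains smooth even if $U$ has stagnation points.

\smallskip
\noindent\textbf{Weak instability.} The profile \eqref{shape} is a jet, and we cannot expect it to be stable. However, its concave part and its convex part live on widely separated scales. We deduce that a Rayleigh mode of wave number $k$ grows at a rate at most $o(1)|k|$, as $\kappa\to0$ and then $A\to\infty$. Such growth uses up only a small part of the radius of analyticity. The main point is then to have a radius that does not depend on $A$ and $\kappa$. For this we use time-dependent conformal coordinates in which the outer edge $Y=(W-U)/\kappa$ is flat.

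\smallskip
\noindent\textbf{The viscous solution.} We write the vorticity equation near the wall in terms of Ukai's unknown \cite{Ukai}, for which no-slip is a Dirichlet condition. The spectral information gives a symmetrizer, as in the theory of hyperbolic systems \cite{KL}, and hence a linear estimate uniform in $\nu$. The combination of Fourier weights with Gaussian weights, and the splitting of the vorticity into an inner and an outer part, follow \cite{Mae,HWYZ,WYZ1}. We obtain a solution up to an error $\exp(-c\nu^{-3/4})$. This is small enough for the elementary $L^2$ stability estimate, which loses only $\exp(C\nu^{-1/2})$.

\subsection{Notations}

\begin{enumerate}[label=(\arabic*)]
\item We set $\eps=\sqrt\nu$, $\tau=t+4$ and $S_\sigma=\{x\in\mathbb C/2\pi\mathbb Z:|\Im x|<\sigma\}$.
\item $f_k$ is the $k$-th Fourier coefficient in the tangential variable. $|D|$ is the multiplier $|k|$, and $\alpha=\eps|D|$.
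\item $\nabla^\perp=(\pa_2,-\pa_1)$. If $u=\nabla^\perp\psi$ we call $\omega=\Delta\psi$ the vorticity. $\Delta_D^{-1}$ is the Dirichlet solution operator; in the exterior case we take the bounded solution.
\item We extend $u^E=\nabla^\perp\psi^E$ to $[-3,T]$, with $\psi^E=0$ on the wall. We fix $\eta\in C_c^\infty(\cO)$ equal to $1$ near $\bigcup_t\supp\omega^E(t)$. By Schwarz reflection, $U$, $p$ and all their time derivatives are holomorphic and bounded in a fixed strip.
\item $\vartheta(t)\in[0,1]$ is smooth, equal to $0$ for $t\le-\frac34$ and to $1$ for $t\ge-\frac12$.
\item $C_0$ denotes constants that depend only on $\cO$, $u^E$ and $T$. The constants $C_A$ may also depend on $A$. No constant depends on $\eps$.
\end{enumerate}

\section{New formulations and functional framework}

\subsection{Functional spaces}\label{sec:spaces}

We consider functions of $(X,Z)\in\T\times\R_+$ on a time interval $[t_0,T]$. Let $\sigma(t)\le\sigma_0$ and $\beta(t)$ be positive and nonincreasing. Let $\varrho(Z)$ be the distance from $Z$ to a set of one or two points. Put
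\[
m(t,k)=(1+\sigma_0|k|)^2e^{\sigma(t)|k|},\qquad \rho(t,Z)=e^{\beta(t)\varrho(Z)^2},\qquad \|f\|_{\cH}=\|m(t,D)\rho f\|_{L^2},
\]
\[
\|f\|_{\cV}=\|\langle D\rangle^{1/2}f\|_{\cH}+\|\pa_Zf\|_{\cH}+\|\alpha f\|_{\cH}+\|\varrho f\|_{\cH}.
\]
The scalar product of $\cH$ is $\langle\cdot,\cdot\rangle$. Let $\cV_0=\{f\in\cV:f|_{Z=0}=0\}$. Its dual $\cV_0'$ with respect to $\cH$ consists of the sums $\langle D\rangle^{1/2}f^0+\pa_Zf^1+\alpha f^2+\varrho f^3$ with $f^i\in\cH$. We define
\[
\cX=\{f:\ f,\pa_tf\in L^2_t\cV,\ f(t_0)=0\},\qquad \cY=\{f:\ f,\pa_tf\in L^2_t\cV_0',\ f(t_0)=0\}.
\]
The weights decrease in time, so $\cX\subset L^\infty_t\cV$. Hence a linear or bilinear map from $\cV$ to $\cV_0'$, bounded together with its time derivative, is bounded from $\cX$ to $\cY$.

Let $\mathbf h$ be the space of sequences with $\langle k\rangle^{-1/2}m(t,k)a_k\in\ell^2$. It is a convolution algebra, like $H^{3/2}(\T)$. All our product estimates use this and the following two facts:
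\begin{equation}\label{prod}
\begin{gathered}
\big\|\langle k\rangle\|\rho f_k\|_{L^2}+\langle k\rangle\|f_k\|_{L^1}+\|\rho\pa_Zf_k\|_{L^2}+\|\rho f_k\|_{L^\infty}\big\|_{\mathbf h}\le C\|f\|_{\cV},\\
|\langle f,\varphi\rangle|\le C\big\|\|\rho f_k\|_{L^2}\big\|_{\mathbf h}\|\varphi\|_{\cV}.
\end{gathered}
\end{equation}
Given coefficients will always be holomorphic in $S_{6\sigma_0}$, so that they act boundedly in the tangential variable.

\subsection{The boundary layer}

\begin{proposition}\label{prop:layer}
There are $\sigma_*,\beta_*>0$, depending only on $\cO$, $u^E$ and $T$, with the following property. Let $A$ be large, $0<\kappa\le\kappa_0(A)$ and $L=A/\kappa$. Then there are smooth functions $W(t,x)$, $u^w(t,x,z)$ and $\mathsf u(t,x,z)$ on $[-1,T]\times S_{\sigma_*}\times[0,\infty)$, holomorphic in $x$ and real for real $x$, such that the following holds with $H=(W-U)/A$.
\begin{enumerate}[label=(\arabic*)]
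\item $|W-A|+|H-1|+|\pa_tH|\le C_0/A$.
\item $u^w=WE(Hz/\sqrt\tau)+q^w$ does not depend on $\kappa$, and
\[
\lim_{A\to\infty}\ \sup_{t,x}\sum_{j\le2}\int_0^\infty|\pa_z^jq^w|^2e^{|H|^2z^2/4\tau}dz=0 .
\]
\item $|\mathsf u-u^w+AH\min\{z/L,1\}|\le C_A\kappa\le1$.
\item $u^P(t,x,Y)=\mathsf u(t,x,Y/H)$ solves \eqref{Prandtl}. The function $\mathsf u-U$ and all its derivatives are $O(e^{-\beta_*z^2})$, with constants depending on $A$ and $\kappa$.
\end{enumerate}
\end{proposition}

\subsection{Reformulation near the boundary}

Let $\mathsf c(t)=\frac1{2\pi}\int_\T H^{-1}dx$, and let $F(t,\cdot)$ be the inverse of $x\mapsto\mathsf c^{-1}\int_0^xH^{-1}$. Then $F':=\pa_XF=\mathsf c\,H(t,F)$. We can fix $\delta>0$, independent of $A$ and $\kappa$, with two properties. First, $F$ is holomorphic on $S_{4\delta}$ with values in $S_{\sigma_*/2}$, and $|F-X|+|\pa_tF|\le C_0/A$ there. Second, $\Gamma\circ F$ is injective on $S_{3\delta}$, and its image does not meet $\supp\eta$. Near the wall we use the conformal coordinates
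\[
(X,y)\mapsto\Gamma(F(t,X+iy)),\qquad y=\eps Z,\qquad g=|(\Gamma\circ F)'|^{-2}.
\]

Consider $u=\nabla^\perp(\psi^e+\eps\phi(t,X,Z))$, where $\psi^e$ is harmonic and $\psi^e=\phi=0$ on the wall. Identifying complex numbers with vectors, set
\[
v=g\,(\pa_y\psi^e,-\pa_X\psi^e)-\frac{\pa_tF}{F'}(t,X+iy).
\]
In the variables $(X,Z)$ the fluid particles move with velocity
\[
B_1=v_1+g\pa_Z\phi,\qquad B_2=Z\,\frac{v_2}{y}-g\pa_X\phi .
\]
The vorticity is $g\Omega/\eps$, where $\Omega=(\pa_Z^2-\alpha^2)\phi$. The Jacobian of the coordinates is $1/g$, so
\begin{equation}\label{change}
(\pa_t+u\cdot\nabla-\nu\Delta)\frac{g\Omega}\eps=\frac g\eps\Big\{\pa_t\Omega+\pa_X(B_1\Omega)+\pa_Z(B_2\Omega)-(\pa_Z^2-\alpha^2)(g\Omega)\Big\}.
\end{equation}
We introduce $q=(\pa_Z+\alpha)\phi$ and the operators
\[
\cS f(Z)=\int_0^Ze^{-\alpha(Z-Z')}f(Z')\,dZ',\qquad \cR f(Z)=\int_Z^\infty e^{-\alpha(Z'-Z)}f(Z')\,dZ' .
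\]
Then $\phi=\cS q$, $\Omega=(\pa_Z-\alpha)q$ and $\cR=-(\pa_Z-\alpha)^{-1}$. The bracket in \eqref{change} equals $(\pa_Z-\alpha)(\pa_tq+\mathcal N(\mathbf c,q))$, where $\mathbf c=(g,v_1,v_2/y)$ collects the coefficients and
\begin{equation}\label{defN}
\mathcal N(\mathbf c,q)=-\cR\pa_X(B_1\Omega)+(1-\alpha\cR)(B_2\Omega)-(\pa_Z+\alpha)(g\Omega).
\end{equation}
The no-slip condition is $q|_{Z=0}=-\pa_y\psi^e|_{y=0}$.

Let $\mathbf c^0$ be the value of $\mathbf c$ at $y=0$ when $\psi^e=\psi^E$. Its first entry is $g_0=F'^{-2}$. Put
\[
q^P(t,X,Z)=F'\,\big(\mathsf u(t,F,\mathsf cZ)-U(t,F)\big),
\]
and let $(b_1,b_2)$ be the field $(B_1,B_2)$ obtained from $\mathbf c^0$ and $q^P$ with $\eps=0$. Then
\begin{equation}\label{defb}
b_1=\frac{\mathsf u(t,F,\mathsf cZ)-\pa_tF}{F'},\qquad \pa_t\frac1{g_0}+\pa_X\frac{b_1}{g_0}+\pa_Z\frac{b_2}{g_0}=0,\qquad b_2|_{Z=0}=0 .
\end{equation}
So $b$ is the Prandtl velocity in the variables given by $(x,Y)=(F,F'Z)$, and $\pa_Zq^P=F'^2\pa_Yu^P$. The $Y$-derivative of \eqref{Prandtl} says that the bracket in \eqref{change} vanishes for $\eps=0$. Integrating from $Z$ to $\infty$ we find
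\begin{equation}\label{qP}
\pa_tq^P+\mathcal N(\mathbf c^0,q^P)\big|_{\eps=0}=0,\qquad q^P|_{Z=0}=-\pa_y\psi^E|_{y=0}.
\end{equation}
By Proposition \ref{prop:layer}, $|b_1|\le C_0A$, and $b_1$ differs by at most $C_0$ from a function independent of $X$. Cauchy's estimate and \eqref{defb} give, on $S_{2\delta}$,
\begin{equation}\label{bbounds}
|\pa_Xb_1|+|\pa_Zb_2|+|g_0|\le C_0,\qquad \Re g_0\ge\tfrac12 .
\end{equation}

The next proposition concerns the Rayleigh equation for a complex profile $b(Z)$:
\begin{equation}\label{Ray}
(b-c)(\phi''-a^2\phi)=b''\phi,\qquad \phi\in H^1_0(\R_+)\setminus\{0\},\quad a>0 .
\end{equation}

\begin{proposition}\label{prop:Ray}
There is $C_*$, depending only on $\cO$, $u^E$ and $T$ and larger than the constant in \eqref{bbounds}, with the following property. Given $\sigma_1>0$, let $A$ be large enough and then $\kappa$ small enough. If $t\in[-1,T]$ and $\sigma_1\le|\Im X|\le\delta$, then \eqref{Ray} with $b=b_1(t,X,\cdot)$ has no solution with $|\Im c|\ge C_*|\Im X|$.
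\end{proposition}

We now fix the parameters. Take $t_0=-1$, $\varrho=Z$ and $\beta_0=\min\{\beta_*/4,1\}$. Take the weights $\sigma(t)$ and $\beta(t)$ that Lemma \ref{lem:weights} associates with \eqref{bbounds}, with $\Lambda\ge2C_*$ and $\sigma_0\le\delta/20$. \emph{These weights do not depend on $A$ or $\kappa$.} We may therefore fix $A$ and $\kappa$ by Proposition \ref{prop:Ray}, with $\sigma_1=\sigma(T)$. These choices are in force everywhere except in Sections \ref{sec:layer} and \ref{sec:Ray} and the Appendix.

Write $b_1'=\pa_Zb_1=g_0\pa_Zq^P$. For $\phi=\cS w$ and $\Omega=(\pa_Z-\alpha)w$, define
\begin{equation}\label{defL}
\cL_\eps w=-\cR\pa_X(b_1\Omega+b_1'\pa_Z\phi)+(1-\alpha\cR)(b_2\Omega-b_1'\pa_X\phi)-(\pa_Z+\alpha)(g_0\Omega).
\end{equation}
Let $\cZ\subset\cX$ be the space with norm $\|w\|_{\cX}+\|\pa_t^2w\|_{L^2_t\cV_0'}$.

\begin{proposition}\label{prop:lin}
For $0<\eps\le1$ and $f\in\cY$, the problem $\pa_tw+\cL_\eps w=f$, $w|_{Z=0}=0$, has a unique solution $w\in\cZ$. It satisfies $\|w\|_{\cZ}\le C\|f\|_{\cY}$.
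\end{proposition}

The three propositions are proved in Sections \ref{sec:layer}--\ref{sec:lin}.

\subsection{The coupled system}

Let $\chi(y)$ be smooth, equal to $1$ for $y\le\delta$ and to $0$ for $y\ge2\delta$. Given $q$, we define the outer vorticity $\omega$ on $\R^2$ and the outer stream function $\psi^e$ on $\cO$ by
\begin{equation}\label{outer}
\left\{\begin{aligned}
&\pa_t\omega+\nabla^\perp(\eta\psi^e)\cdot\nabla\omega=\nu\vartheta\Delta\omega,\qquad \omega(-1)=\omega^E(-1),\\
&\psi^e=\psi^E+\Delta_D^{-1}\big(\eta(\omega-\omega^E)\big)+\eps\vartheta\,\Psi[q],\qquad \Psi[q]=-\Delta_D^{-1}\big([\Delta,\chi]\cS q\big).
\end{aligned}\right.
\end{equation}
The function $\psi^e$ is harmonic for $y<\delta$. We truncate the corresponding coefficients:
\[
\mathbf c^\eps=\mathbf c^0+\chi(\eps^{3/4}Z)\big(\mathbf c(t,X,\eps Z)-\mathbf c^0\big).
\]
For $q=q^P+w$ we put $\mathcal G(w)=\pa_tq+\mathcal N(\mathbf c^\eps,q)-(\pa_t+\cL_\eps)w$. The system to be solved is
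\begin{equation}\label{inner}
(\pa_t+\cL_\eps)w=-\vartheta\,\mathcal G(w),\qquad w|_{Z=0}=-\pa_y(\psi^e-\psi^E)|_{y=0}.
\end{equation}
The factor $\vartheta$ only serves to avoid compatibility conditions at $t=-1$.

\section{The estimates of the nonlinear and coupling terms}

For a function $a(X,Z)$, let $\|a\|_{(1)}$ be the $\mathbf h$-norm of the sequence $\|a_k\|_{L^\infty}+\|(\pa_Za_k,ka_k)\|_{L^2+L^\infty}$. Let $\|a\|_{(2)}$ be the infimum, over decompositions $a=a^0+Za^1$, of the $\mathbf h$-norm of $\|a^0_k\|_{L^\infty}+\langle k\rangle\|a^1_k\|_{L^\infty}$.

\begin{lemma}\label{lem:prod}
The operators $\langle Z\rangle\cR$, $\alpha\cR$ and $\langle Z\rangle^{-1}\alpha\cR\langle Z\rangle$ are bounded on $\cH$, uniformly in $\eps\in[0,1]$. For $q\in\cV$ and $\Omega=(\pa_Z-\alpha)q$,
\begin{gather*}
\|\cR\pa_X(a\Omega)\|_{\cV_0'}\le C\|a\|_{(1)}\|q\|_{\cV},\qquad \|(1-\alpha\cR)(a\Omega)\|_{\cV_0'}\le C\|a\|_{(2)}\|q\|_{\cV},\\
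\|\pa_Z\cS q\|_{(1)}+\|\pa_X\cS q\|_{(2)}\le C\|q\|_{\cV}.
\end{gather*}
\end{lemma}

\begin{proof}
On the mode $k$, the kernel of $\rho\cR\rho^{-1}$ is $e^{-(\eps|k|+\beta(Z+Z'))(Z'-Z)}\mathbf 1_{Z<Z'}$. The Schur test gives the first assertion. Young's inequality gives $\|\rho\cR f_k\|_{L^2}\le C\|\rho f_k\|_{L^1+L^2}$. From $\cR(\pa_Z-\alpha)=-1$ we get
\begin{equation}\label{ibp}
\cR(a\Omega)=-aq-\cR\big((\pa_Za)q-[\alpha,a]q\big).
\end{equation}
For $k=j+l$ we thus have two bounds:
\begin{align*}
\|\rho\cR(a_j\Omega_l)\|_{L^2}&\le C\|a_j\|_{L^2+L^\infty}\|\rho\Omega_l\|_{L^2},\\
\|\rho\cR(a_j\Omega_l)\|_{L^2}&\le C\big(\|a_j\|_{L^\infty}+\|(\pa_Za_j,\eps ja_j)\|_{L^2+L^\infty}\big)\|\rho q_l\|_{L^2}.
\end{align*}
Write $|k|\le|j|+|l|$, and use the first bound with $|j|$ and the second with $|l|$. Then \eqref{prod} gives the first estimate. In the second estimate, the term with $a^0$ is handled by \eqref{prod}, and the term with $a^1$ lies in $\langle Z\rangle\cH\subset\cV_0'$. For the last one, note that $\pa_Z\cS=1-\alpha\cS$ is bounded on $L^2$ and $L^\infty$ on each mode, that $\pa_Z^2\cS q=\pa_Zq-\alpha\pa_Z\cS q$, and that $\|\cS q_k\|_{L^\infty}\le\|q_k\|_{L^1}$.
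\end{proof}

In particular, $\cL_\eps$ and $\pa_t\cL_\eps$ are bounded from $\cV$ to $\cV_0'$, uniformly in $\eps$.

\begin{lemma}\label{lem:outer}
Let $\eps$ be small, $\|w\|_{\cZ}\le1$ and $q=q^P+w$. Then \eqref{outer} has a unique solution. There is $\ell(w)\in\cZ$, vanishing for $t\le-\frac34$, such that $\ell(w)|_{Z=0}=-\pa_y(\psi^e-\psi^E)|_{y=0}$. Moreover
\[
\|\omega-\omega^E\|_{L^\infty_tH^5}+\|\psi^e-\psi^E\|_{H^1_tL^\infty(y\le3\delta/4)}+\|\ell(w)\|_{\cZ}\le C\eps ,
\]
and in these norms the three quantities are Lipschitz in $w$ with constant $C\eps$. Finally, $|\omega|\le Ce^{-c/\eps^2}$ wherever $\eta\ne1$.
\end{lemma}

\begin{proof}
The commutator $[\Delta,\chi]$ is supported in $\{\delta\le y\le2\delta\}$. Insert the Green function, and transpose $[\Delta,\chi]$ and $\cS$. At points $\mathbf x$ outside that set we obtain
\[
\Psi[q](t,\mathbf x)=\int_0^\infty\!\!\int_\T\mathsf k(t,\mathbf x;X',\eps Z')\,q(t,X',Z')\,dX'dZ' .
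\]
The kernel $\mathsf k$ is smooth and independent of $\eps$. It is harmonic in $\mathbf x$, and it vanishes for $\mathbf x\in\pa\cO$ and for $\eps Z'\ge2\delta$. So $\Psi[q]$ is bounded in $H^1_tC^s$ for every $s$, both on $\supp\eta$ and on $\{y\le3\delta/4\}$.

The operator $\eta\Delta_D^{-1}\eta$ gains two derivatives, and $\omega^E$ solves \eqref{outer} when $\eps=0$. The usual $H^s$ estimates for transport equations, in which the viscous term has a good sign, give a solution with $\|\omega-\omega^E\|_{L^\infty_tH^6}\le C\eps$. They also give the Lipschitz bound in $H^5$. Differentiating the equation once in time, we get the same bounds in $H^2_tL^2$. The bounds on $\psi^e$ follow.

Let $K(t,y')$ be the operator in the tangential variable with kernel $\pa_y\mathsf k|_{y=0}$. This kernel is holomorphic in $X\in S_{\delta/2}$. Take $\zeta\in C_c^\infty([0,\infty))$ with $\zeta(0)=1$, and set
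\[
\ell(w)=-\zeta(Z)\,\pa_y\Delta_D^{-1}\big(\eta(\omega-\omega^E)\big)\big|_{y=0}-\eps\vartheta\int_Z^\infty K(t,\eps Z')q(Z')\,dZ' .
\]
The integral $\int_Z^\infty$ gains either one $Z$-derivative or a factor $\langle Z\rangle^{-1}$, and $K$ is smoothing. So the last operator and its time derivatives map $\cH$ to $\cV$ and $\cV_0'$ to $\cH$. This proves the bounds on $\ell$.

Finally, $\omega(t,\mathbf x)$ is the expectation of $\omega^E(-1)$ at the end of a backward stochastic trajectory. Its drift is within $C\eps$ of the Lipschitz field $\nabla^\perp(\eta\psi^E)$. Suppose $\eta(\mathbf x)\ne1$. By Gronwall's lemma, the trajectory can end in $\supp\omega^E(-1)$ only if the driving Brownian motion reaches size $c/\eps$. This has probability at most $Ce^{-c/\eps^2}$.
\end{proof}

\begin{lemma}\label{lem:G}
We have $\|\vartheta\mathcal G(0)\|_{\cY}\le C\eps$. On the ball of radius $r\le1$ in $\cZ$, the map $\vartheta\mathcal G$ is Lipschitz into $\cY$ with constant $C(\eps^{1/4}+r)$.
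\end{lemma}

\begin{proof}
By Lemma \ref{lem:outer} and Schwarz reflection, $\mathbf c^\eps$ is holomorphic in $X\in S_{\delta/2}$. The difference $\mathbf c^\eps-\mathbf c^0$ and its $Z$-derivative are $O(\min\{\eps^{1/4},\eps\langle Z\rangle\})$ in $H^1_t$. They depend on $w$ with Lipschitz constant $C\eps$.

The function $q^P$ has a larger radius of analyticity and faster Gaussian decay than our norms require. Since $|e^{-\alpha s}-1|\le\eps|k|s$, replacing $\eps$ by $0$ in $\mathcal N(\mathbf c^\eps,q^P)$ costs $O(\eps)$. Together with \eqref{qP}, this gives the bound on $\mathcal G(0)$.

Now expand $\mathcal N(\mathbf c^\eps,q^P+w)$ with $\mathbf c^\eps$ fixed. The quadratic part is bounded by Lemma \ref{lem:prod}. The linear part has the form \eqref{defL}, with the following changes in the coefficients:
\begin{itemize}
\item $b_1$ changes by $O(\eps^{1/4})$ in $\|\cdot\|_{(1)}$, and $b_2$ by $O(\eps^{1/4})$ in $\|\cdot\|_{(2)}$. Here we use that $\alpha\cS q^P=O(\eps)$ in $W^{1,\infty}$ and that $\cS q^P-\int_0^Zq^P=O(\eps Z)$.
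\item $b_1'$ changes by $O(\eps e^{-2\beta_0Z^2})$, and $g_0$ by $O(\eps^{1/4})$.
\end{itemize}
So the linear part differs from $\cL_\eps$ by $O(\eps^{1/4})$ as an operator from $\cX$ to $\cY$. Finally, $\mathcal N$ is linear in $\mathbf c$, so the dependence of $\mathbf c^\eps$ on $w$ adds $C\eps$ to the Lipschitz constant.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{main}}

\underline{Solution of the coupled system.} Given $w$, let $\bar w$ be the solution of
\[
(\pa_t+\cL_\eps)\bar w=-\vartheta\mathcal G(w)-(\pa_t+\cL_\eps)\ell(w),\qquad \bar w|_{Z=0}=0 .
\]
By Proposition \ref{prop:lin} and Lemmas \ref{lem:outer} and \ref{lem:G}, for small $\eps$ the map $w\mapsto\bar w+\ell(w)$ is a contraction of a ball of radius $C\eps$ in $\cZ$. Its fixed point is real and solves \eqref{inner}.

\smallskip
\underline{The approximate solution.} For $t\ge-\frac12$ put $u^a=\nabla^\perp(\psi^e+\eps\chi\cS q)$. This field vanishes on the wall, and its vorticity is $\eta\omega+\chi g\Omega/\eps$.

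We have $\pa_Z\cS q=q^P+O(\eps)$ and $|\cS q|+|\pa_X\cS q|\le C$ pointwise. On $\{\delta\le y\le 2\delta\}$ the function $\pa_y\cS q=q/\eps-|D|\cS q$ is bounded, and hence so is $[\Delta,\chi]\cS q$. The point with coordinates $(X,y)$ has $x=F+O(y^2)$ and $d=F'y+O(y^2)$. It follows that $u^a$ satisfies \eqref{expansion} on $[-\frac12,T]$. Moreover $u^a=u_1+u_2$, where $u_1=u^E+\nabla^\perp(\eps\chi\cS q^P)$ and
\begin{equation}\label{split}
\|\nabla u_1\|_{L^\infty}\le C\eps^{-1},\qquad\|\nabla u_2\|_{L^2}\le C\eps^{1/2}.
\end{equation}

Consider the residual $\mathfrak r=(\pa_t+u^a\cdot\nabla-\nu\Delta)(\eta\omega+\chi g\Omega/\eps)$, which has bounded support. Use \eqref{change}, and eliminate the time derivatives by \eqref{outer} and \eqref{inner}. Every remaining term is a derivative of order at most two of a product with two factors. One factor is bounded by a power of $1/\eps$. The other is either $\omega$ restricted to $\{\eta\ne1\}$, or $\Omega$ restricted to $\{Z\ge\delta\eps^{-3/4}\}$. By Lemma \ref{lem:outer} and the Gaussian weight,
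\[
|(\mathfrak r,\varphi)|\le Ce^{-c\eps^{-3/2}}\|\nabla^2\varphi\|_{L^2}
\]
for every smooth $\varphi$ that vanishes near the wall and is constant near infinity. The fields $\nabla^\perp\varphi$ are all the solenoidal test fields. In the exterior case $\pa_tu^a$ has no circulation at infinity. Hence $u^a$ solves \eqref{NS} with a force of size $Ce^{-c\eps^{-3/2}}$ in $L^\infty_t\dot H^{-1}$.

\smallskip
\underline{The exact solution.} Let $u^\nu$ be the global solution of \eqref{NS} with $u^\nu(-\frac12)=u^a(-\frac12)$. It is smooth for $t\ge0$. Put $\mathsf w=u^\nu-u^a$. The energy identity, \eqref{split} and Ladyzhenskaya's inequality give
\[
\frac d{dt}\|\mathsf w\|_{L^2}^2+\nu\|\nabla\mathsf w\|_{L^2}^2\le\frac C\eps\|\mathsf w\|_{L^2}^2+\frac C\nu e^{-2c\eps^{-3/2}} .
\]
So $\mathsf w=O(\eps^N)$ in $L^\infty_tL^2\cap L^2_tH^1$ for every $N$.

It remains to pass to $L^\infty$. In the standard $H^1$ estimate for $u^\nu$, the Gronwall coefficient is at most $C(1+\nu^{-1}\|u^a\|_{L^\infty}^2+\nu^{-3}\|\mathsf w\|_{L^4}^4)$. Its integral over any interval of length $\nu$ is bounded. The uniform Gronwall lemma, followed by the standard $H^2$ estimate, bounds $\|\nabla u^\nu(t)\|_{H^1}$ on $[0,T]$ by a power of $1/\eps$. The norm $\|u^a\|_{C^{1/2}}$ is also bounded by such a power, since $q\in L^\infty_t\cV$. Therefore $\|\mathsf w\|_{L^\infty}\le C\|\mathsf w\|_{L^2}^{1/3}\|\mathsf w\|_{C^{1/2}}^{2/3}\le C\eps$. This proves \eqref{expansion}. \qed

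\subsection{Proof of Theorem \ref{thm:all} and Corollary \ref{cor:pv}}

Approximate the initial vorticity in $L^2$ by uniformly bounded functions in $C_c^\infty(\cO)$. By Yudovich's stability estimate \cite{Yud}, for each $n$ one of the corresponding Euler flows is within $1/n$ of $u^E$ in $C([0,n];L^2)$. By Theorem \ref{main}, for all $\nu\le\nu_n$ there is a solution of \eqref{NS} within $2/n$ of $u^E$ in this norm. Choose $\nu_n$ decreasing to $0$, and use the $n$-th family for $\nu\in(\nu_{n+1},\nu_n]$. The dissipation vanishes by the energy equalities for \eqref{NS} and \eqref{Euler}.

By \cite{DDMW} (see also \cite{MP}), for each collision-free solution of the Kirchhoff--Routh system in a smooth bounded domain there are smooth Euler flows whose vorticities converge to $\sum_i\gamma_i\delta_{z_i(t)}$ in distributions, uniformly on $[0,T]$. The same diagonal argument gives the corollary. \qed

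\subsection{Proof of Theorem \ref{thm:generic}}

We adapt a category argument that is known for the Euler equations \cite{Lions,Gal}. Let $\mathcal A\subset L^2_\sigma$ be the dense set of data with vorticity in $C_c^\infty(\cO)$. For $a\in\mathcal A$ let $u_a$ be the Euler flow, and put $r_n(a)=\frac1n\exp(-\int_0^n\|\nabla u_a\|_{L^\infty}dt)$. Denote by $u^{\nu}[u_0]$ the solution of \eqref{NS} with datum $u_0$. Let $\mathcal U_n$ be the set of those $u_0$ for which there are $a\in\mathcal A$ and $j\ge n$ with
\[
\|u_0-a\|_{L^2}<r_n(a),\qquad \sup_{[0,n]}\|u^{\nu_j}[u_0]-u_a\|_{L^2}<\frac1n .
\]
This set is open, because $u^{\nu_j}[u_0]$ depends continuously on $u_0$. It is dense by Theorem \ref{main}.

Let $u_0\in\bigcap_n\mathcal U_n$, with corresponding $a_n$ and $j_n$. Then $a_n\to u_0$. For fixed $n$ and large $n'$ we have $\|a_{n'}-a_n\|_{L^2}<r_n(a_n)$. The $L^2$ stability estimate for \eqref{Euler} then gives $\sup_{[0,n]}\|u_{a_{n'}}-u_{a_n}\|_{L^2}\le1/n$. So $u_{a_n}$ converges in $C([0,T];L^2)$ for every $T$. The limit is a weak solution with constant energy, and $u^{\nu_{j_n}}[u_0]$ has the same limit. \qed

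\section{Construction of the boundary layer}\label{sec:layer}

In this section we prove Proposition \ref{prop:layer}. We use the spaces of Section \ref{sec:spaces} with $\eps=0$. The strip of analyticity will be reduced several times, always independently of $A$ and $\kappa$.

\subsection{The fast stream}

Set $a_1=-p$. Define $a_2,\dots,a_5$, with zero mean, by
\[
\pa_xa_{j+1}=-\pa_ta_j-\frac12\pa_x\sum_{i+l=j}a_ia_l ,
\]
and let $\bar a=\sum_jA^{-j}a_j$. We look for a solution $W=A+\bar a+r$ of
\begin{equation}\label{Burgers}
\pa_tW+W\pa_xW+\pa_xp=0 .
\end{equation}
In the frame $x-At$, the remainder must satisfy $\pa_tr=-\pa_x(\bar ar+r^2/2)+O(A^{-5})$. On the ball $|r|\le1/A$, the right side has Lipschitz constant $O(1/A)$ in the scale of bounded holomorphic functions on strips. The abstract Cauchy--Kovalevskaya theorem \cite{Nis} gives a solution with $r(-3)=0$ for a time of order $A$. It satisfies $r=O(A^{-5})$ on $[-3,T]$ in a smaller strip. Each time derivative costs a factor $A$, so
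\begin{equation}\label{Wexp}
\pa_t^j\big(W-A+p/A\big)=O(A^{-2}),\qquad j\le2 .
\end{equation}
This proves (1). Subtracting the equations for $W$ and $U$ gives
\begin{equation}\label{Heq}
\pa_tH+\pa_x\Big(H\,\frac{W+U}2\Big)=0 .
\end{equation}

\subsection{The wall layer}

We solve \eqref{Prandtl} with $W$ in place of $U$. We shall need the solution at $Y=Hz$ with $H$ complex. We therefore introduce a parameter $\mu\in\mathbb C$ with $|\mu-1|<s/A$, where $s>0$ will be fixed independently of $A$. Put
\[
E_\mu(\xi)=E(\mu\xi),\qquad \cQ(f,h)=f\pa_xh-\Big(\int_0^\xi\pa_xf\Big)\pa_\xi h .
\]
On $[-3,T]$ we solve, with $q=0$ at $\xi=0$ and at $t=-3$,
\begin{equation}\label{wall}
\pa_tq-\frac1\tau\Big(\mu^{-2}\pa_\xi^2+\frac\xi2\pa_\xi\Big)q+\cQ(WE_\mu,q)+\cQ(q,WE_\mu)+\cQ(q,q)=\vartheta(t+2)\,r_\mu,
\end{equation}
\[
r_\mu=(1-E_\mu)\pa_tW+\Big(1-E_\mu^2+E_\mu'\int_0^\xi E_\mu\Big)W\pa_xW .
\]
Recall that $E''+\frac\xi2E'=0$. For real $\mu$ and $t\ge-\frac52$, equation \eqref{wall} says that $WE_\mu+q$ solves the Prandtl equation with $Y=\mu\sqrt\tau\,\xi$.

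\smallskip
\underline{The good unknown.} Take $\rho=e^{\xi^2/8}$ and $\sigma(t)=\sigma_0e^{-(t+3)}$, with $\sigma_0$ small. Following Ignatova and Vicol \cite{IV}, we set $G=\cD q$, where $\cD=\pa_\xi+\xi/2$. For $\tilde f=\rho f$, integration by parts gives
\[
\|\rho\cD f\|_{L^2}^2+\tfrac14\|\tilde f\|_{L^2}^2=\|\pa_\xi\tilde f\|_{L^2}^2+\tfrac1{16}\|\xi\tilde f\|_{L^2}^2=\|\rho\pa_\xi f\|_{L^2}^2-\tfrac14\|\tilde f\|_{L^2}^2 .
\]
If $f(0)=0$, the middle expression is at least $\frac34\|\tilde f\|_{L^2}^2$. So $G$ determines $q=\rho^{-2}\int_0^\xi\rho^2G$. Using also $\cD(\xi q)=\xi G+q$, we get on each mode
\begin{equation}\label{qG}
\|\rho(q,\pa_\xi q,\xi q)\|_{L^2}\le C\|\rho G\|_{L^2},\qquad \|\rho(\xi G,\pa_\xi^2q,\xi\pa_\xi q,\xi^2q)\|_{L^2}\le C\|\rho\pa_\xi G\|_{L^2}.
\end{equation}

For a function $f$, define the functional $f^\sharp$ on $\cV$ by $\varphi\mapsto-\langle f,\pa_\xi\varphi\rangle$. It determines $f$. We have $\|f^\sharp\|_{\cV'}\le\|f\|_{\cH}$, and $f^\sharp=\cD f$ if $f|_{\xi=0}=0$. We apply $\sharp$ to \eqref{wall}. The key identity is
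\[
\cD\big(\cQ(AE,q)+\cQ(q,AE)\big)=A\pa_x\cD\Big(Eq-E'\int_0^\xi q\Big)=AE\pa_xG .
\]
Define $\cL^A$ on $\cV$ by
\[
\langle\cL^AG,\varphi\rangle=\frac1\tau\langle\pa_\xi G,\pa_\xi\varphi\rangle+\frac1{2\tau}\langle G,\varphi\rangle+A\langle E\pa_xG,\varphi\rangle .
\]
With $\theta=WE_\mu-AE$, equation \eqref{wall} is equivalent to
\begin{equation}\label{Geq}
\pa_tG+\cL^AG=\Big(\vartheta(t+2)r_\mu+\frac{\mu^{-2}-1}\tau\pa_\xi^2q-\cQ(\theta,q)-\cQ(q,\theta)-\cQ(q,q)\Big)^\sharp .
\end{equation}
The term $AE\pa_x$ is skew-symmetric and independent of time. Hence Lemma \ref{lem:fixed} applies on $\cV$ with constants \emph{independent of $A$}.

\smallskip
\underline{The perturbation terms.} We have $|\theta|\le C_0(s+1/A)$. The derivatives $\pa_\xi\theta$ and $\pa_\xi^2\theta$ obey the same bound with an extra factor $e^{-\xi^2/5}$. The same holds after one time derivative. Write
\[
\cQ(\theta,q)+\cQ(q,\theta)=\Big[\pa_x(\theta q)-\pa_\xi\theta\int_0^\xi\pa_xq\Big]-\Big(\int_0^\xi\pa_x\theta\Big)\pa_\xi q .
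\]
The bracket vanishes at $\xi=0$, so we apply $\cD$ to it and use \eqref{prod} and \eqref{qG}. The last term, and the term with $\pa_\xi^2q$ in \eqref{Geq}, are estimated in $\cH$ by \eqref{qG}. So the linear terms on the right of \eqref{Geq} have norm at most $C_0(s+1/A)$ from $\cV$ to $\cV'$. We now fix $s$ small. Next,
\[
\cQ(q_1,q_2)^\sharp=q_1\pa_xG_2+\pa_\xi q_1\pa_xq_2-\pa_xq_1\pa_\xi q_2-\Big(\int_0^\xi\pa_xq_1\Big)\Big(\pa_\xi G_2-\frac{q_2}2\Big).
\]
This is a bounded bilinear map by \eqref{prod}, because $\|q_k\|_{L^1\cap L^\infty}\le C\|\rho G_k\|_{L^2}$.

\smallskip
\underline{The source.} The source is not small, but its response is. By \eqref{Wexp}, it equals $\vartheta(t+2)\pa_xp\otimes\mathfrak g+O(1/A)$ in $H^1_t\cV'$. Here $\mathfrak g$ is a fixed functional on $H^1(\R_+,\rho^2d\xi)$. We can approximate $\mathfrak g$ in the dual norm by $Ef$ with $f\in C_c^\infty(0,\infty)$, and
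\[
(\pa_t+\cL^A)\big(A^{-1}\vartheta(t+2)\,pf\big)=\vartheta(t+2)\,\pa_xp\,Ef+O_f(1/A).
\]
The inverse of $\pa_t+\cL^A$ is bounded uniformly in $A$. So the response tends to $0$ in $\cX$ as $A\to\infty$, uniformly in $\mu$. Lemma \ref{lem:fixed} gives a solution $q_\mu$ of \eqref{wall} with $\|\cD q_\mu\|_{\cX}\to0$. It is holomorphic in $\mu$, and unique in a fixed small ball.

\smallskip
\underline{Extension to a sector.} For real $\mu$ we have $q_\mu(\xi)=q_1(\mu\xi)$. Indeed, by \eqref{qG} the substitution $\xi\mapsto\lambda\xi$, $1\le\lambda\le2$, is bounded in our norm. We apply it to $q_1$ if $\mu>1$ and to $q_\mu$ if $\mu<1$, and use uniqueness. It follows that $q_1$ extends holomorphically to the sector $|\arg\xi|<s/A$, and that $q_1(\mu\xi)=q_\mu(\xi)$ for $\xi>0$. Since $|\arg H|\le C_0|\Im x|/A$, in a strip independent of $A$ we may define
\[
q^w(t,x,z)=q_1(t,x,Hz/\sqrt\tau).
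\]
Assertion (2) follows from \eqref{qG} and $\cX\subset L^\infty_t\cV$, with $\mu=H/|H|$.

\smallskip
\underline{Smoothness.} For each complex $x$, equation \eqref{wall} is a one-dimensional heat equation with a Dirichlet condition, and $q$ vanishes near $t=-3$. The other terms contain at most one $\xi$-derivative of $q$, and their coefficients grow at most linearly. Derivatives in $x$ are controlled by Cauchy's estimate. Local parabolic estimates therefore gain one $\xi$-derivative and half a time derivative at each step, with an arbitrarily small loss in the strip and in the Gaussian exponent. So $\mathsf d:=u^w-W$ is smooth, and it is $O(e^{-2\beta_1z^2})$ with all its derivatives. The exponent $\beta_1\in(0,1)$ depends only on $T$.

\subsection{The layer of constant vorticity}

We fix $A$ and work on $[-2,T]$. In the variable $z=Y/H$, the Prandtl equation reads $\mathcal P(u)=0$, where
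\[
\mathcal P(u)=\pa_tu+u\pa_xu+V[u]\pa_zu+\pa_xp-H^{-2}\pa_z^2u,
\]
\[
V[u]=-\frac{z\pa_tH}H+V'[u],\qquad V'[u]=-\frac1H\pa_x\Big(H\int_0^zu\Big).
\]
We have $\mathcal P(u^w)=0$. Let $n(z)$ be smooth and equal to $\min\{z,L\}$ for $|z-L|\ge1$. Let $\varphi\in C_c^\infty(0,L)$ be equal to $1$ on $[1,L-1]$, with $\int_0^1\varphi=1$. We take their derivatives bounded independently of $L$. We look for
\[
\mathsf u=\bar u+\kappa h(t,x)\varphi(z)+q,\qquad\bar u=u^w-\kappa Hn,\qquad q|_{z=0}=0 .
\]
The scalar $h$ accounts for the displacement caused by the wall layer.

Let $R=R(A)$ be a large number, chosen below, and assume $L>R+2$. Put
\[
\varrho=\min\{|z-R|,|z-L|\},\quad z_*=\frac{R+L}2,\quad \mathsf D=\int_0^\infty\mathsf d\,dz,\quad Q=\int_0^{z_*}q\,dz,
\]
\[
\mathcal E(h,q)=\pa_th+\pa_x\Big(Wh+\frac\kappa2h^2+H(\mathsf D+Q)\Big).
\]
We solve $\mathcal E=0$ together with $\mathcal P(\mathsf u)-\kappa\varphi\mathcal E=0$. Write $h=h_0+h_1$, where
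\[
\pa_th_0+\pa_x(Wh_0+H\mathsf D)=0,\qquad h_0(-2)=0 .
\]
Since $|\Im W|\le C_0/A$, the method of characteristics shows that $h_0$ is holomorphic in a strip independent of $A$.

\smallskip
\underline{The vertical velocity.} As in \eqref{bbounds}, we have $|\pa_x\bar u|+|\pa_zV[\bar u]|\le C_0$. Moreover $\int_0^L\bar u\,dz=L(W+U)/2+O(C_A)$. So \eqref{Heq} gives $|V[\bar u]|\le C_A$ at $z=L$. This is the reason for our choice of $H$. Since $\kappa\|\varphi\|_{L^1}\le C_A$, the function $V^0=V[\bar u+\kappa h_0\varphi]$ satisfies
\begin{equation}\label{V0}
|V^0|\le C_0\min\{z,|z-L|\}+C_A\le C_0\varrho+C_0R+C_A,\qquad|\pa_zV^0|\le C_A .
\end{equation}
The same bounds hold for $\pa_tV^0$, with $C_A$ in place of $C_0$. We take the weights of Lemma \ref{lem:weights} for the coefficients $(\bar u,V^0,H^{-2})$, with $\beta_0=\beta_1/4$. They do not depend on $A$, $R$ or $\kappa$.

\smallskip
\underline{The residual.} Define $\mathcal J_0$ by $\kappa\mathcal J_0(h)=\mathcal P(\bar u+\kappa h\varphi)-\kappa\varphi\mathcal E(h,0)$. It does not contain $\pa_th$, and it is a linear combination of $1$, $h$, $\pa_xh$ and $h\pa_xh$. We claim that the coefficients and their time derivatives are bounded by
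\begin{equation}\label{resid}
C_A\exp\big(-\beta_1\min\{z,|z-L|\}^2\big).
\end{equation}
For $z\le1$ this follows from $\mathcal P(u^w)=0$. For $1\le z\le L-1$, put $f=\kappa(h-Hz)$. Then
\[
\mathcal P(\bar u+\kappa h\varphi)=\pa_tf+\pa_x(u^wf)+f\pa_xf-\kappa H\big(V[u^w]+V'[f]\big)+V'[f]\pa_z\mathsf d .
\]
Replace $u^w$ by $W$, $\int_0^zu^w$ by $Wz+\mathsf D$, and $\pa_z\mathsf d$ by $0$. The errors are $O(\kappa z^2e^{-2\beta_1z^2})$. In what remains the terms in $z$ and $z^2$ cancel, and we are left with $\kappa\mathcal E(h,0)$. For $z\ge L-1$ we have
\[
\bar u+\kappa h\varphi=U+\mathsf d+\kappa\big(H(L-n)+h\varphi\big).
\]
The last bracket is bounded and vanishes for $z\ge L+1$. So the claim follows there from the equation for $U$ and the bound on $V[\bar u]$.

\smallskip
\underline{The fixed point.} We multiply the terms of order $\kappa$ by $\vartheta(t+1)$, which changes nothing for $t\ge-\frac32$. The system becomes
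\begin{equation}\label{sysB}
\left\{\begin{aligned}
&\pa_tq+\pa_x(\bar uq)+V^0\pa_zq-H^{-2}\pa_z^2q+V'[q]\pa_z\mathsf d\\
&\qquad\qquad=-q\pa_xq-V'[q+\kappa h_1\varphi]\pa_zq-\kappa\vartheta(t+1)\mathcal J,\\
&\pa_th_1+\pa_x(Wh_1+HQ)=-\kappa\vartheta(t+1)\,h\pa_xh,
\end{aligned}\right.
\end{equation}
where
\[
\mathcal J=\mathcal J_0(h)+\pa_x(h\varphi q)+h\varphi'V'[q]+\pa_x\Big(Hn'\int_{z_*}^zq+H(n'-\varphi)Q\Big).
\]

Consider first the term $V'[q]\pa_z\mathsf d$. For $z'<z<R$ we have $\rho(z)/\rho(z')\le e^{-2\beta(R-z)(z-z')}$. So the squared Hilbert--Schmidt norm of $q\mapsto e^{-2\beta_1z^2}\int_0^zq$ on $L^2(\rho^2dz)$ is at most
\[
\int_0^Re^{-4\beta_1z^2}\min\Big\{z,\frac1{4\beta(R-z)}\Big\}dz+\int_R^\infty ze^{-2\beta_1z^2}dz .
\]
This tends to $0$ as $R\to\infty$, uniformly in $L$. Hence
\[
|\langle V'[q]\pa_z\mathsf d,q\rangle|\le o_R(1)\|\langle D\rangle^{1/2}q\|_{\cH}^2 .
\]
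The constant $c$ in Lemma \ref{lem:weights} does not depend on $R$. We can therefore fix $R$ so that the left side of the first equation satisfies \eqref{Garding}, uniformly in $\kappa$. The operator $\pa_x(W\,\cdot)$ satisfies \eqref{Garding} as well. The linear part of \eqref{sysB} is triangular, so Lemma \ref{lem:fixed} applies to it.

By \eqref{prod} and $\kappa\|\varphi\|_{L^1}\le C_A$, the quadratic terms are bounded uniformly in $\kappa$. By \eqref{resid}, so is $\mathcal J_0$. The functions $\varphi'$ and $n'-\varphi$ are supported where $\rho\le C_A$. It remains to consider $n'\int_{z_*}^zq$. On $[0,R]\cup[L,L+1]$ we again have $\rho\le C_A$. For $R\le z\le L$ and $z'$ between $z$ and $z_*$, we have $\rho(z)/\rho(z')\le e^{-\beta(z-z')^2}$. So this operator is bounded on $L^2(\rho^2dz)$, uniformly in $L$.

For small $\kappa$ we obtain a solution of \eqref{sysB} with $\|(q,h_1)\|_{\cX}\le C_A\kappa$. This gives (3). The parabolic bootstrap of the previous subsection gives smoothness and (4), with $\sigma_*=\sigma(T)/2$ and $\beta_*=\beta(T)/2$. All the functions are real for real $x$, by uniqueness. This completes the proof of Proposition \ref{prop:layer}. \qed

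\section{Estimates for the Rayleigh equation}\label{sec:Ray}

In this section we prove Proposition \ref{prop:Ray}. We begin with a quantitative form of Rayleigh's inflection point theorem.

\begin{lemma}\label{lem:concave}
Let $b=A'E(sZ)+c_0+\tilde b$, where $A'\ge1$, $c_0\in\R$, and $s$ lies in a fixed compact subset of $(0,\infty)$. Suppose that
\[
\|\tilde b\|_{L^\infty}+\|e^{s^2Z^2/8}\tilde b''\|_{L^2}\le\gamma\le A'.
\]
Then every solution of \eqref{Ray} has $|\Im c|\le C\gamma$, where $C$ does not depend on $A'$, $a$, $c_0$ or $\gamma$.
\end{lemma}

\begin{proof}
Assume $|\Im c|>\gamma$. Normalize $\int|\phi'|^2+a^2|\phi|^2=1$, so that $|\phi|^2\le Z$. Put
\[
\mathfrak m=-A'\pa_Z^2\big(E(sZ)\big)=\frac{A's^3Z}{2\sqrt\pi}e^{-s^2Z^2/4},\qquad I=\int_0^\infty\frac{\mathfrak m|\phi|^2}{|b-c|^2}.
\]
Then $\int\mathfrak m|\phi|^2\le A'$ and $\int|\tilde b''|^2|\phi|^2/\mathfrak m\le C\gamma^2/A'$. Multiplying \eqref{Ray} by $\bar\phi/(b-c)$ and using the Cauchy--Schwarz inequality, we get
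\[
\Big|1-\int_0^\infty\frac{\mathfrak m|\phi|^2}{b-c}\Big|\le C\gamma\,(I/A')^{1/2}.
\]
The integral is at most $(A'I)^{1/2}$ in modulus, so $A'I\ge1/C$. Taking imaginary parts gives $(|\Im c|-\gamma)I\le C\gamma(I/A')^{1/2}$. Hence $|\Im c|\le\gamma+C\gamma(A'I)^{-1/2}\le C\gamma$.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{prop:Ray}.}
Let $b^w$, $b_W$ and $b_U$ be given by the formula for $b_1$ in \eqref{defb}, with $\mathsf u$ replaced by $u^w$, $W$ and $U$. Like $b_1$, they have imaginary parts bounded by $C_0|\Im X|$. For fixed $A$, Proposition \ref{prop:layer} (3) gives
\begin{equation}\label{bprofile}
b_1=b^w+(b_U-b_W)\min\{\mathsf cZ/L,1\}+O(\kappa).
\end{equation}

\underline{The wall layer.} The arguments of $W$ and $F'$ are $O(|\Im X|/A)$. So, by Proposition \ref{prop:layer} (2), Lemma \ref{lem:concave} applies to $b^w$ with
\[
A'=|W/F'|,\qquad s=|F'|/\sqrt\tau,\qquad \gamma=C_0|\Im X|+o(1)\quad(A\to\infty).
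\]
For $|\Im X|\ge\sigma_1$ and $A$ large we have $\gamma\le2C_0|\Im X|$. We choose $C_*\ge2C_0$ so that the conclusion of the proposition holds for $b^w$, and then we fix $A$.

\smallskip
\underline{The full profile.} Suppose that the conclusion fails along a sequence $\kappa_n\to0$, with data $t_n,X_n,a_n,c_n,\phi_n$ and profiles $b_n$. We may assume that $t_n$ and $X_n$ converge, that $a_n$ and $a_nL_n$ converge in $[0,\infty]$, and that $c_n\to c\in\mathbb C\cup\{\infty\}$. In the variable $\xi=a_nZ$, put
\[
k_n=\frac{(b_n-c_n)^2}{(1+|c_n|)^2},\qquad f_n=\frac{\phi_n}{b_n-c_n},\qquad h_n=k_n\pa_\xi f_n .
\]
Then $|k_n|$ is bounded above and below, and \eqref{Ray} becomes
\[
\pa_\xi f_n=h_n/k_n,\qquad\pa_\xi h_n=k_nf_n,\qquad f_n(0)=0 .
\]
Both functions vanish at infinity. Normalize them so that $|f_n|+|h_n|$ has maximum $1$, attained at $\xi_n$. They are then uniformly Lipschitz.

Suppose first that $\xi_n\to\infty$. The derivative $Z\pa_Z$ of the main part of \eqref{bprofile} is bounded uniformly in $n$. So, along a subsequence, $k_n(\xi_n+\cdot)$ tends locally uniformly to a nonzero constant. In the limit we get a nonzero bounded solution of $f''=f$ on $\R$, which is impossible.

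We may therefore assume that $\xi_n$ is bounded. In the limit we get a nonzero bounded solution of $(kf')'=kf$ on $\R_+$, with $f(0)=0$. By \eqref{bprofile} there are three cases.
\begin{enumerate}[label=(\roman*)]
\item $c\ne\infty$ and $a_n\to a\in(0,\infty)$. Then $(b^w-c)f$ is a bounded solution of the Rayleigh equation for $b^w$. It decays exponentially, since $\pa_Z^2b^w$ is integrable. This has been excluded above.
\item $c\ne\infty$ and $a_nL_n/\mathsf c\to l\in(0,\infty)$. The limit profile is $b=b_W+(b_U-b_W)\min\{\xi/l,1\}$. Up to a factor, $\phi=(b-c)f$ equals $\sinh\xi$ for $\xi<l$ and $e^{l-\xi}\sinh l$ for $\xi>l$. The continuity of $(b-c)\phi'-b'\phi$ at $\xi=l$ gives
\[
c=b_U+(b_W-b_U)\frac{1-e^{-2l}}{2l}.
\]
So $c$ lies on the segment $[b_U,b_W]$. Hence $|\Im c|\le C_0|\Im X|$, a contradiction.
\item In all other cases $k$ is constant. Then $f$ is a multiple of $\sinh\xi$, which is unbounded. \qed
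\end{enumerate}

\section{Energy estimates near the boundary}\label{sec:lin}

In this section we prove Proposition \ref{prop:lin}. By Lemma \ref{lem:fixed}, it suffices to solve the problem for $f\in L^2_t\cV_0'$ with $w(-1)=0$, and to prove
\begin{equation}\label{goal}
\|w\|_{L^2_t\cV}\le C\|f\|_{L^2_t\cV_0'} .
\end{equation}
The bound on $\pa_t^2w$ then follows from the equation.

\smallskip
\underline{The principal part.} We apply \eqref{ibp} with $a=b_1$ and with $a=b_2$. In the terms containing $\phi$ we use $1-\alpha\cR=-\cR\pa_Z$. This gives $\cL_\eps=\mathcal M\pa_X+\mathcal T+\mathcal C$, where
\begin{gather*}
\mathcal M=b_1+\cR(b_1'+b_1''\cS),\qquad \mathcal T=b_2\pa_Z-(\pa_Z+\alpha)g_0(\pa_Z-\alpha),\\
\mathcal Cw=(\pa_Xb_1)w+\cR\big((\pa_Xb_1')\alpha\cS w\big)-\pa_X\cR[\alpha,b_1]w+(1-\alpha\cR)[\alpha,b_2]w+\alpha\cR\big((\pa_Zb_2)w\big).
\end{gather*}
The operators $\eps\pa_X\cR$ and $[|D|,b_1]$ are bounded on $\cH$. Hence $\|\mathcal Cw\|_{\cH}\le C\|\langle Z\rangle w\|_{\cH}$. The operator $\mathcal M$ is bounded on $\cH$. For fixed $\eps>0$, inequality \eqref{Garding} therefore follows from \eqref{coer2}, with a constant depending on $\eps$. This gives existence and uniqueness. It remains to prove \eqref{goal} uniformly in $\eps$.

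For $a\in[0,\infty)$, let $M(t,X,a)$ be the operator $\rho\mathcal M\rho^{-1}$ on $L^2(\R_+)$, with $X$ frozen and $\alpha$ replaced by $a$. Put $M(t,X,\infty)=b_1$. The functions $b_1'$ and $\rho b_1''$ have Gaussian decay. So $M-b_1$ is a Hilbert--Schmidt operator, and $M$ is norm-continuous in $(t,X,a)$ up to $a=\infty$. Define
\[
N_\pm(t,X,a)=\Lambda\sigma(t)\pm iM(t,X\mp i\sigma(t),a),\qquad X\in\T .
\]
We regard $N(X,k)=N_{\operatorname{sgn}k}(t,X,\eps|k|)$ as an operator-valued symbol. Since
\[
|e^{-\eps|k+1|s}-e^{-\eps|k|s}|\le C/\langle k\rangle\qquad(s\ge0),
\]
the symbols $\rho\cR\rho^{-1}$, $\rho b_1''\cS\rho^{-1}$ and $N$ belong to the class $\Sigma$ of Lemma \ref{lem:symbols}, uniformly in $\eps$. Put $\tilde w=m\rho w$ and recall that $\dot\sigma=-\Lambda\sigma$. By Lemma \ref{lem:symbols},
\begin{equation}\label{conj}
\pa_t\tilde w+\Op(N)|D|\tilde w+m\rho(\mathcal T-\dot\beta Z^2)w=m\rho f+\tilde r,\qquad\|\tilde r\|_{L^2}\le C\|\langle Z\rangle\tilde w\|_{L^2}.
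\end{equation}

\underline{The spectrum.} Let $|\Im c|\ge C_*\sigma$. By \eqref{bbounds}, $b_1-c$ is invertible at $X\mp i\sigma$. By the Fredholm alternative, $c$ is in the spectrum of $M$ only if it is an eigenvalue. Let $\rho w$ be an eigenfunction, and put $\phi=\cS w$. If $0<a<\infty$, applying $\pa_Z-a$ shows that $\phi$ solves \eqref{Ray}. This contradicts Proposition \ref{prop:Ray}. If $a=0$, the eigenvalue equation is $(b_1-c)\phi'=b_1'\phi$ with $\phi(0)=0$, so $\phi=0$. The case $a=\infty$ is clear. Since $\Lambda\ge2C_*$, the spectrum of $N_\pm$ lies in $\{\Re\lambda\ge\Lambda\sigma/2\}$.

\smallskip
\underline{The symmetrizer.} Write $N_\pm=N^0+N^1$, where $N^0$ is the multiplication by $\Lambda\sigma\pm ib_1$. Then $N^0+N^{0*}\ge\Lambda\sigma$. The parameters $(t,X,a)$ range over a compact set, so $e^{-sN_\pm}$ decays exponentially, uniformly in these parameters. Set
\[
P_\pm=\int_0^\infty e^{-sN_\pm^*}(N^0+N^{0*})e^{-sN_\pm}ds=I-\int_0^\infty e^{-sN_\pm^*}(N^1+N^{1*})e^{-sN_\pm}ds=:I+Q_\pm .
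\]
Then $P_\pm N_\pm+N_\pm^*P_\pm=N^0+N^{0*}$. Hence, for some $c_1>0$,
\begin{equation}\label{sym}
I+Q_\pm\ge c_1,\qquad \Re\big((I+Q_\pm)N_\pm\big)\ge c_1 .
\end{equation}
The operators $Q_\pm$ are compact and self-adjoint. They are continuous in the parameters and vanish at $a=\infty$. The inequalities \eqref{sym} persist under small perturbations, with a smaller $c_1$. After an approximation we may therefore assume that $Q_\pm$ is smooth in $(t,X,a)$, vanishes for large $a$, and has its range in a fixed finite-dimensional subspace of $C_c^\infty(0,\infty)$. The symbol $Q=Q_{\operatorname{sgn}k}(t,X,\eps|k|)$ then belongs to $\Sigma$, uniformly in $\eps$.

Let $\Pi$ be the projection onto the modes $|k|\ge k_0$, and put $\mathsf Q=\frac12\Pi(\Op(Q)+\Op(Q)^*)\Pi$. By Lemma \ref{lem:symbols} we can fix $k_0$ so large that
\[
\mathsf E(t)=\big((I+\mathsf Q)\tilde w,\tilde w\big)_{L^2}
\]
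is equivalent to $\|\tilde w\|_{L^2}^2$. The operator $\mathsf Q-\Op(Q)$ has order $-1$. So the same lemma and \eqref{sym} give
\begin{equation}\label{hor}
\Re\big(\Op(N)|D|\tilde w,(I+\mathsf Q)\tilde w\big)_{L^2}\ge c\||D|^{1/2}\tilde w\|_{L^2}^2-C\|\tilde w\|_{L^2}^2 .
\end{equation}

\underline{The energy estimate.} By the choice of $Q$, the operators $\pa_Z\mathsf Q$, $\alpha\mathsf Q$, $Z\mathsf Q$ and $\pa_t\mathsf Q$ are bounded on $L^2$, uniformly in $\eps$. Therefore
\[
\big|\big(m\rho(\mathcal T-\dot\beta Z^2)w,\mathsf Q\tilde w\big)_{L^2}\big|\le C\|w\|_{\cV}\|w\|_{\cH}.
\]
We pair \eqref{conj} with $(I+\mathsf Q)\tilde w$, and use this bound, \eqref{hor} and \eqref{coer2}. We obtain
\[
\frac{d\mathsf E}{dt}+c\|w\|_{\cV}^2\le C\mathsf E+C\|f\|_{\cV_0'}^2 .
\]
Gronwall's lemma gives \eqref{goal}. \qed

\appendix
\section{Some technical lemmas}

\begin{lemma}\label{lem:weights}
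Let $b_1(t,X,Z)$, $b_2(t,X,Z)$ and $g(t,X)$ be holomorphic in $X\in S_{\sigma'}$ and real for real $X$. Assume that $b_1$ is bounded and that
\[
|\pa_Xb_1|+|g|\le C_0,\qquad\Re g\ge1/C_0,\qquad|b_2|\le C_0\varrho+C_1,\qquad|\pa_Zb_2|\le C_1 .
\]
Let $\beta_0\in(0,1]$ and $\Lambda\ge\Lambda_0(C_0,\sigma')$. Let $\sigma_0$ be small in terms of $C_0,\sigma',\beta_0,\Lambda,T$, and put
\[
\sigma(t)=\sigma_0e^{-\Lambda(t+3)},\qquad\beta(t)=\beta_0e^{-\Lambda(t+3)} .
\]
Then, for $f\in\cV_0$,
\begin{gather}
\Re\big\langle(b_1\pa_X-\dot\sigma|D|)f,f\big\rangle\ge c\||D|^{1/2}f\|_{\cH}^2-C\|f\|_{\cH}^2,\label{coer1}\\
\Re\big\langle(b_2\pa_Z-(\pa_Z+\alpha)g(\pa_Z-\alpha)-\dot\beta\varrho^2)f,f\big\rangle\ge c\|(\pa_Zf,\alpha f,\varrho f)\|_{\cH}^2-C\|f\|_{\cH}^2 .\label{coer2}
\end{gather}
The constants do not depend on $\eps$ or $\varrho$, and only $C$ depends on $C_1$.
\end{lemma}

\begin{proof}
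We may assume $6\sigma_0\le\sigma'$. In this proof $K$ denotes constants that depend only on $C_0$ and $\sigma'$. We have
\[
\Big|\frac{m(k)}{m(l)}-1\Big|\le3|k-l|e^{3\sigma_0|k-l|}\min\Big\{\sigma_0,\ \sigma+\frac1{|l|}\Big\}.
\]
Put $\tilde f=m\rho f$, and write $\|\cdot\|$ for the $L^2$ norm. The nonzero Fourier coefficients of $b_1$ are at most $C_0e^{-\sigma'|j|}$. So replacing $mb_1m^{-1}$ by $b_1$ changes $\langle b_1\pa_Xf,f\rangle$ by at most $K\sigma\||D|^{1/2}\tilde f\|^2+K\|\tilde f\|^2$. Also $|\Re(b_1\pa_X\tilde f,\tilde f)|\le C_0\|\tilde f\|^2$. This gives \eqref{coer1} if $\Lambda\ge2K$.

For each $Z$, as operators on $L^2(\T)$,
\[
\|mgm^{-1}-g\|\le K\sigma_0,\qquad \|mb_2m^{-1}-b_2\|\le K\sigma_0(\varrho+C_1).
\]
Let $\theta=2\beta\varrho\varrho'$. Since $\tilde f$ vanishes at $Z=0$, we have $\|(\pa_Z-\alpha)\tilde f\|=\|(\pa_Z\tilde f,\alpha\tilde f)\|$. For small $\sigma_0$ the diffusion term is therefore
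\[
\Re\big(mgm^{-1}(\pa_Z-\alpha-\theta)\tilde f,(\pa_Z-\alpha+\theta)\tilde f\big)\ge\frac1{2C_0}\|(\pa_Z\tilde f,\alpha\tilde f)\|^2-K\beta^2\|\varrho\tilde f\|^2 .
\]
Integrating by parts in the term with the real coefficient $b_2$, we get
\[
\Re\big(mb_2m^{-1}(\pa_Z-\theta)\tilde f,\tilde f\big)\ge-\frac1{4C_0}\|\pa_Z\tilde f\|^2-K(\beta+\sigma_0^2)\|\varrho\tilde f\|^2-C\|\tilde f\|^2 .
\]
Since $-\dot\beta=\Lambda\beta$, inequality \eqref{coer2} follows if $\Lambda\ge4K$ and $\sigma_0^2\le\beta(T)$.
\end{proof}

\begin{lemma}\label{lem:fixed}
Let $\cL(t):\cV_0\to\cV_0'$ be bounded, with $\|\pa_t\cL\|\le K$. Suppose that for each $f\in L^2_t\cV_0'$ the problem $\pa_tw+\cL w=f$, $w(t_0)=0$, has a unique solution in $L^2_t\cV_0$, of norm at most $K\|f\|_{L^2_t\cV_0'}$. This holds in particular, with a bound depending only on $c$, $C$ and $T$, if
\begin{equation}\label{Garding}
\Re\big\langle(\cL-\dot\sigma|D|-\dot\beta\varrho^2)w,w\big\rangle\ge c\|w\|_{\cV}^2-C\|w\|_{\cH}^2 .
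\end{equation}
Then $(\pa_t+\cL)^{-1}:\cY\to\cX$ is bounded in terms of $K$.

Consequently, let $\mathcal B_1:\cX\to\cY$ be linear and small, and let $\mathcal B_2:\cX\times\cX\to\cY$ be bilinear and bounded. If $w_0=(\pa_t+\cL)^{-1}f$ is small in $\cX$, then the equation $(\pa_t+\cL)w=f+\mathcal B_1w+\mathcal B_2(w,w)$ has a unique solution in a fixed small ball, and $\|w\|_{\cX}\le2\|w_0\|_{\cX}$.

The same holds for functions independent of $Z$. When $\beta$ is constant, it also holds with $\cV$ in place of $\cV_0$.
\end{lemma}

\begin{proof}
Under \eqref{Garding}, the function $m\rho w$ solves a coercive variational problem in fixed Hilbert spaces, and J.-L. Lions' theorem \cite[Ch.~3]{LM} applies. Now let $f\in\cY$, and extend $w$ and $f$ by zero for $t<t_0$. The weights decrease in time, so we may apply the assumed estimate to backward difference quotients. This gives
\[
\|\pa_tw\|_{L^2_t\cV}\le CK\big(\|\pa_tf\|_{L^2_t\cV_0'}+K\|w\|_{L^2_t\cV}\big).
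\]
The nonlinear statement is the contraction principle.
\end{proof}

Let $\Sigma$ be the class of symbols $a(X,k)$, with values in the bounded operators on a Hilbert space, such that for all $j$
\[
\|\pa_X^ja(X,k)\|+\langle k\rangle\|\pa_X^j(a(X,k+1)-a(X,k))\|\le C_j .
\]
Put $\Op(a)f=\sum_ke^{ikX}a(X,k)f_k$. We say that an operator has order $r$ if it maps $H^s_X$ to $H^{s-r}_X$ for all $s$.

\begin{lemma}\label{lem:symbols}
Let $a,b\in\Sigma$. The following statements hold with constants that depend only on the bounds assumed.
\begin{enumerate}[label=(\arabic*)]
\item $\Op(a)$ has order $0$. The operators $\Op(a)\Op(b)-\Op(ab)$, $\Op(a)^*-\Op(a^*)$ and $\langle D\rangle^s\Op(a)\langle D\rangle^{-s}-\Op(a)$ have order $-1$.
\item If $\Re a\ge c>0$, then $\Re(\Op(a)f,f)_{L^2}\ge\frac c2\|f\|_{L^2}^2-C\|\langle D\rangle^{-1/2}f\|_{L^2}^2$.
\item If $a$ is also holomorphic and bounded in $X\in S_{6\sigma_0}$, then $m\Op(a)m^{-1}$ differs from $\Op(a(X-i\sigma\operatorname{sgn}k,k))$ by an operator of order $-1$.
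\end{enumerate}
\end{lemma}

\begin{proof}
Expand $a=\sum_je^{ijX}a_j(k)$. For every $n$,
\[
\|a_j(k)\|\le C_n\langle j\rangle^{-n},\qquad\|a_j(k+l)-a_j(k)\|\le C_n\langle j\rangle^{-n}\langle l\rangle^2\langle k\rangle^{-1}.
\]
Comparing the matrices of the operators in the Fourier basis gives (1). For (2), apply (1) to $(\Re a-c/2)^{1/2}$, which belongs to $\Sigma$ by the holomorphic functional calculus. For (3), use
\[
\Big|\frac{m(k+j)}{m(k)}-e^{\sigma j\operatorname{sgn}k}\Big|\le C\langle j\rangle^2e^{3\sigma_0|j|}\langle k\rangle^{-1}
\]
together with $\|a_j(k)\|\le Ce^{-6\sigma_0|j|}$.
\end{proof}

\end{document}
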